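\documentclass[a4paper,11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title[Range and speed of linearly reinforced walks]{Range and speed of linearly reinforced random walks on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the trajectories of the linearly edge-reinforced random walk and the vertex-reinforced jump process on $\Z^d$, without assuming that the reinforcement is strong or weak. We prove a Carne--Varopoulos inequality in which time is replaced by the number of visited sites. In every dimension and for every initial weight, the squared displacement is almost surely at most a constant times the range times the logarithm of time. In mean, at exponential times, no logarithm is needed. For $d\ge3$ we deduce a finite-size criterion for transience, which gives a gap in the possible speeds that is uniform in the dimension. At and below the critical weight, the displacement is almost surely at most $t^{(2d-1)/(5d-4)+o(1)}$, which is $t^{5/11+o(1)}$ in three dimensions.
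\end{abstract}

\maketitle

\section{Introduction}

The linearly edge-reinforced random walk (LERRW) of Coppersmith and Diaconis crosses an edge with probability proportional to its initial weight $a$ plus the number of its earlier crossings. On $\Z^d$ with $d\ge3$, it is recurrent below a critical weight and transient above it. The same is true of its continuous-time relative, the vertex-reinforced jump process (VRJP). Through the supersymmetric hyperbolic sigma model \cite{DSZ,ST}, this transition serves as a model of the Anderson transition.

This paper is about how far these walks travel. Two examples motivate our results. On the half-line with $a=1$, Takei \cite{Takei} proved that the position $Z_n$ of the LERRW satisfies
\[
\limsup_{n\to\infty}\frac{Z_n}{\log_4 n}=1\quad\text{a.s.}
\]
His proof uses the independence of the transition probabilities in the mixing environment, which is lost on graphs with cycles. At the other extreme, for $d\ge3$ and large $a$, the walk is diffusive \cite{SZ}, like simple random walk, which visits order $n$ sites in $n$ steps. Both kinds of behavior are consistent with the single inequality
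\begin{equation}\label{eq:informal}
(\text{displacement})^2\le C\times(\text{number of visited sites})\times\log(\text{time}).
\end{equation}

Our first result is that \eqref{eq:informal} holds for every dimension and every initial weight, with Gaussian tails. Thus a walk that travels a distance $R$ in polynomial time leaves a trace of at least about $R^2$ sites, however often it revisits them.

We then use this to study the whole recurrent regime in $d\ge3$, together with the critical point. Large traces must meet one another. We show that if the walk leaves just one box quickly enough, these meetings force it to be transient. As a result, at and below the critical weight the displacement exponent is at most $5/11$ in every dimension $d\ge3$.

\section{Definitions and Results}

\subsection{Model}
Let $W=(W_e)$ be positive weights on the edges of a graph. The VRJP $X=\{X_t\}_{t\ge0}$ jumps from $x$ to a neighbor $y$ at rate $W_{xy}L_y(t)$, where
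\[
L_y(t):=1+\int_0^t 1_{\{X_s=y\}}\,ds.
\]
On $\Z^d$ we fix $a>0$ and treat two cases together:
\begin{itemize}
\item[(V)] $W_e=a$ for every edge;
\item[(E)] the $W_e$ are independent $\mathrm{Gamma}(a,1)$ variables.
\end{itemize}
We write $P^W_x$ for the law of $X$ started at $x$, $P_x$ for its average over $W$, and $P=P_0$. In case (E), the sequence $Z=\{Z_n\}$ of vertices visited by $X$ is the LERRW with initial weight $a$ (\cite{ST}, Theorem 1). In the notation of \cite{Takei}, this corresponds to $\alpha=0$ and $\Delta=1/a$. There is no explosion, since the weights at distance $r$ are a.s.\ $O(\log r)$.

Let $|x|$ be the supremum norm and $\|x\|$ the Euclidean norm. For $z\in\R^d$ put $B_r(z):=\{y\in\Z^d:|y-z|\le r\}$, and let $B_r:=B_r(0)$. Define
\[
A_t:=\{X_s:s<t\},\quad \sigma_S:=\inf\{t:X_t\in S\},\quad \tau_R:=\inf\{t:X_t\notin B_R\}.
\]
To state almost sure results, let $Y$ stand for $X$ in case (V), and for the discrete-time walk $Z$ in case (E). Put
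\[
Y^*_t:=\max_{s\le t}|Y_s|,\qquad \mathcal R_t:=\#\{Y_s:s\le t\}.
\]
The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $d$ and on an upper bound for $a$.

\subsection{Recurrence classification}
The walk is called \emph{recurrent} if it visits each vertex infinitely often, and \emph{transient} if it visits each vertex finitely often. For each $a$, one of these holds almost surely \cite{SZ}. The next theorem builds on \cite{ACK,DST,DSZ,ST}.

\begin{theorem}[Poudevigne \cite{Pou}]\label{thm:Pou}
Let $d\ge3$. In each of the cases \textup{(V)} and \textup{(E)} there is $a_c\in(0,\infty)$ such that the walk is a.s.\ recurrent for $a<a_c$ and a.s.\ transient for $a>a_c$.
\end{theorem}

\subsection{Main results: Range and speed}
The first theorem holds in all dimensions and for all weights.

\begin{theorem}\label{thm:range}
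Let $d\ge1$ and $a>0$, in case \textup{(V)} or \textup{(E)}.
\begin{itemize}
\item[(i)] For all integers $0\le r<R$ and all $t,n\ge1$,
\[
P\bigl(\tau_R\le t,\ \#\{x\in A_{\tau_R}:|x|\ge r\}\le n\bigr)\le CtR^{d-1}\exp\Bigl(-\frac{c(R-r)^2}{n}\Bigr).
\]
\item[(ii)] If $\zeta$ is an independent exponential time of any mean, then
\[
E\|X_\zeta\|^2\le C\,E[\#A_\zeta].
\]
\item[(iii)] $\displaystyle\limsup_{t\to\infty}\frac{(Y^*_t)^2}{\mathcal R_t\log t}\le C$ a.s.
\end{itemize}
\end{theorem}

For $d\ge3$, let
\begin{equation}\label{eq:gamma}
\gamma:=\frac{5d-4}{2d-1}\in\Bigl[\frac{11}{5},\frac52\Bigr).
\end{equation}
The second theorem is a criterion for transience that involves only one box.

\begin{theorem}\label{thm:criterion}
Let $d\ge3$, in case \textup{(V)} or \textup{(E)}. There is a constant $C$, depending only on $d$ and an upper bound for $a$, with the following property. If
\begin{equation}\label{eq:fast}
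P(\tau_R\le t)>\frac{Ct\log R}{R^{\gamma}}
\end{equation}
for some integer $R\ge2$ and some $t\ge1$, then the walk is a.s.\ transient.
\end{theorem}

Condition \eqref{eq:fast} is open in $a$, so it must also fail at the critical point.

\begin{theorem}\label{thm:speed}
Let $d\ge3$ and $0<a\le a_c$. Then $P(\tau_R\le t)\le CtR^{-\gamma}\log R$ for all $R\ge2$ and $t\ge1$, with $C=C(d)$. Moreover:
\begin{itemize}
\item[(i)] the VRJP with constant weight $a$ satisfies
\[
\lim_{t\to\infty}\frac{|X_t|}{t^{1/\gamma}\log t}=0\quad\text{a.s.};
\]
\item[(ii)] the LERRW with initial weight $a$ satisfies, for every $\varepsilon>0$,
\[
\lim_{n\to\infty}\frac{|Z_n|}{n^{1/\gamma+\varepsilon}}=0\quad\text{a.s.}
\]
\end{itemize}
\end{theorem}

\subsection{Effect of linear reinforcement}
Theorem \ref{thm:range} is false without reinforcement. For simple random walk, (iii) fails when $d=1$, and (ii) fails when $d\le2$. For the LERRW on $\Z$ we have $\mathcal R_n\le2Y^*_n+1$, so (iii) gives $Y^*_n=O(\log n)$. This is the order found in \cite{Takei} on the half-line. In the transient regime, (ii) bounds the diffusion constant by a multiple of the growth rate of the mean range.

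We do not expect the exponent in Theorem \ref{thm:speed} to be sharp. The scaling theory of the Anderson transition suggests that the critical VRJP moves like $t^{1/d}$; see \cite{Wegner,OK}. We do not prove this, and we give no lower bound on the speed.

\subsection{Related works}
Hu, Song and Wang \cite{HSW} extend the results of \cite{Takei} to other initial weights on the half-line. Exponential localization is proved for strips in \cite{DMR}, and for small $a$ on graphs of bounded degree in \cite{ACK,ST}. The Mermin--Wagner bound of Bauerschmidt, Helmuth and Swan \cite{BHS} is a diffusive estimate valid for all $a$; it is expressed in terms of time, not range. For the transient phase away from large $a$, see \cite{BLPS}. For the near-critical VRJP on trees, see \cite{PW}. Bou-Rabee and Peres \cite{BP} bound the range of once-reinforced walk from below in terms of time. We know of no earlier bound in the literature of the form \eqref{eq:informal}, nor of a subdiffusive bound on $\Z^d$ for $a$ near $a_c$.

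Our proofs use several known ideas. Theorem \ref{thm:range} is modeled on the inequality of Carne \cite{Carne} and Varopoulos \cite{Var}, and its proof adapts the forward and backward martingales of Lyons and Zheng \cite{LZ}. The random environment is that of Sabot, Tarr\`es and Zeng \cite{ST,STZ,SZ}. Theorem \ref{thm:criterion} relies on Poudevigne's monotonicity theorem \cite{Pou} and on Pl\"unnecke's inequality. The use of seeds and steering is inspired by Grimmett and Marstrand \cite{GM}.

\section{Preliminaries}

In this section we allow general graphs, possibly with multiple edges. Weights are called \emph{admissible} if they are independent and each is either a positive constant or a $\mathrm{Gamma}(\alpha_e,1)$ variable.

\subsection{Trajectories and time reversal}
Put $\ell_x:=L_x^2-1$. A \emph{trajectory} $\omega$ is a sequence of visits $(x_0,s_0),\dots,(x_k,s_k)$ joined by edges $e_1,\dots,e_k$, where $s_i$ is the increase of $\ell_{x_i}$ during the $i$-th visit. Its duration is $\sum_x(L_x-1)$, where $L$ denotes the final local times. Its \emph{reversal} $\omega^*$ lists the same visits and edges in the opposite order.

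Under the measure $\int_0^\infty P^W_{x_0}(X_{[0,t]}\in\cdot\,)\,dt$, the density of $\omega$ with respect to $ds_0\cdots ds_k$ is
\begin{equation}\label{eq:density}
2^{-k-1}\prod_{i=1}^kW_{e_i}\cdot\exp\Bigl(-\sum_{e=\{x,y\}}W_e(L_xL_y-1)\Bigr)\prod_xL_x^{-1}.
\end{equation}
Indeed, the exponent is the integrated jump rate. Each visit contributes the local time at its start divided by twice the local time at its end, and these ratios telescope at each site (cf.\ \cite{ST}). Note that \eqref{eq:density} is invariant under reversal.

\begin{lemma}\label{lem:jumps}
In case \textup{(E)}, for every $\varepsilon\in(0,1)$, almost surely $X$ makes at least $t^{1-\varepsilon}$ jumps by time $t$ for all large $t$.
\end{lemma}

\begin{proof}
Let $W(x)$ be the total weight at $x$, and let $\kappa=t^{-\varepsilon/2}$. By reversal,
$\int_0^tP^W_0(X_s=y)\,ds=\int_0^tP^W_y(X_s=0)\,ds$.
Translation invariance then gives
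\[
E\int_0^t1_{\{W(X_s)\le\kappa\}}\,ds=tP(W(0)\le\kappa)=O(t\kappa^a).
\]
The jump rate is at least $W(X_s)$. So the integrated rate is at least $\kappa t/2$, except with probability $O(\kappa^a)$. The probability that this holds and there are fewer than $\kappa t/4$ jumps is at most $e^{-c\kappa t}$. Apply the Borel--Cantelli lemma along $t=2^k$.
\end{proof}

\subsection{Excursions and mean conductance}
Let $G$ be a finite graph with admissible weights, and $S$ a set of vertices. Define a measure on the ranges of excursions from $S$ by
\[
\nn_S(\cdot):=\sum_{e=\{x,y\}:\,x\in S,\,y\notin S}E\bigl[W_eP^W_y(A_{\sigma_S}\in\cdot\,)\bigr].
\]
The \emph{mean conductance} between disjoint sets $S$ and $U$ is
\[
\Lambda_G(S,U):=\nn_S\{A:A\cap U\neq\emptyset\}.
\]
We set $\Lambda_G(S,U)=\infty$ if $S$ and $U$ intersect. A finite set $G\subset\Z^d$ is regarded as an induced subgraph. In that case $S$ and $U$ may be any subsets of $\Z^d$, and are first intersected with $G$.

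\begin{lemma}\label{lem:mono}
$\Lambda_G(S,U)$ is symmetric in $S$ and $U$, and nondecreasing in $S$, in $U$ and in the weights. If $G_1,\dots,G_m$ are vertex-disjoint subgraphs of $G$, then
\begin{equation}\label{eq:parallel}
\Lambda_G(S,U)\ge\sum_{j=1}^m\Lambda_{G_j}(S,U).
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app}. The next lemma gives lower bounds on $\nn_S$.

\begin{lemma}\label{lem:reverse}
Let $S\subset G\subset\Z^d$ be finite. Let $\cC$ be a class of subsets of $G$ none of which has a neighbor outside $G$. Then the walk on $\Z^d$ satisfies
\[
\sum_{y\notin S}P_y(\sigma_S\le t,\ A_{\sigma_S}\in\cC)\le t\,\nn_S\{A:A\text{ contains a member of }\cC\}.
\]
\end{lemma}

\begin{proof}
Before $\sigma_S$, the walk jumps from $z$ to $x\in S$ at rate $W_{xz}$. Reverse the trajectory that precedes this jump. By \eqref{eq:density}, the left side equals
\[
\sum_{x\in S,\,z\notin S}\int_0^tE\bigl[W_{xz}P^W_z(s<\sigma_S,\ A_s\in\cC)\bigr]\,ds.
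\]
These probabilities are the same on $G$ as on $\Z^d$.
\end{proof}

\subsection{Reduction to a random walk in random environment}
Consider a finite connected graph with vertex set $V\cup\{\delta\}$. Let $W_{xy}$ be the total weight between $x$ and $y$, and let $\eta_x:=W_{x\delta}$. For $\beta\in\R^V$ put $H=\mathrm{diag}(\beta)-(W_{xy})_{x,y\in V}$, and define
\[
\nu^W(d\beta):=\frac{1_{\{H>0\}}}{\sqrt{\det(2\pi H)}}\exp\Bigl(-\frac12\langle1,H1\rangle-\frac12\langle\eta,H^{-1}\eta\rangle+\langle\eta,1\rangle\Bigr)d\beta.
\]
Let $\psi:=H^{-1}\eta$ on $V$, and $\psi(\delta):=1$.

We use the following facts from \cite{ST,STZ,SZ}. For each $x\in V\cup\{\delta\}$, $\psi(x)\nu^W$ is a probability measure. Sample $\beta$ from it, and run from $x$ the Markov process that crosses $e$ from $y$ to $z$ at rate $W_e\psi(z)/(2\psi(y))$. The result is the VRJP started at $x$, in the time scale $\sum_y\ell_y$. We let $P_x^W$ and $P_x$ include the variable $\beta$, and call the law given $(W,\beta)$ \emph{quenched}.

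The quenched process leaves $y\in V$ at rate $\beta_y/2$. Its jump chain is the random walk with conductances $W_e\psi(y)\psi(z)$, $e=\{y,z\}$. For $S\subset V$, let $\capa(S)$ be the effective conductance between $S$ and $\delta$ in this network. If $h_S(y)$ is the quenched probability of hitting $S$ before $\delta$ from $y$, then $\capa(S)=\sum_y\eta_y\psi(y)h_S(y)$. Hence
\begin{equation}\label{eq:meancap}
E_\delta[\capa(S)]=\Lambda(\delta,S)=\Lambda(S,\delta).
\end{equation}

\begin{lemma}\label{lem:Bayes}
Condition on the trajectory up to a finite stopping time, with local times $L$ and final position $z$. Then the weights $W'_e:=W_eL_xL_y$, $e=\{x,y\}$, are admissible and stochastically dominate the original weights. Given $W'$, the function $\psi':=L_\delta\psi/L$ has the law of $\psi$ under $P^{W'}_z$. Its conductances are $L_\delta^2$ times those of $(W,\psi)$.
\end{lemma}

\begin{proof}
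By \eqref{eq:density}, if $W_e$ is $\mathrm{Gamma}(\alpha_e,1)$ and $e$ was crossed $N_e$ times, then $W'_e$ is conditionally $\mathrm{Gamma}(\alpha_e+N_e,1)$, independently over $e$. Constant weights can only increase. Given $W$ and the trajectory, the law of $\beta$ is proportional to
\[
\psi(z)\exp\Bigl(-\frac12\sum_{x\in V}\beta_x\ell_x-\frac12\ell_\delta\langle\eta,H^{-1}\eta\rangle\Bigr)\nu^W(d\beta).
\]
The substitution $\beta'_x=L_x^2\beta_x$ turns this into a multiple of $\psi'(z)\nu^{W'}(d\beta')$.
\end{proof}

Together with monotonicity, this shows that a capacity with large mean is rarely small.

\begin{lemma}\label{lem:cap}
Let $x\in S\subset V$. Then $E_x[\capa(S)]=1+\Lambda(S,\delta)$. If $\Lambda(S,\delta)\ge\mu$ and $0<\varepsilon\le1$, then
\[
P_x\bigl(\capa(S)\le(1-\varepsilon)\mu\bigr)\le e^{-\varepsilon^2\mu/4}.
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(S,\delta)$. Start the walk at $\delta$, and let $F_\theta$ be the event that $S$ is unvisited when $L_\delta$ reaches $\theta\ge1$. Quenched, the excursions that hit $S$ occur at rate $\capa(S)/2$ per unit of $\ell_\delta$. So
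\[
\varphi(\theta):=P_\delta(F_\theta)=E_\delta\bigl[e^{-(\theta^2-1)\capa(S)/2}\bigr].
\]
By Lemmata \ref{lem:mono} and \ref{lem:Bayes} and \eqref{eq:meancap}, the conditional mean of $\capa(S)$ at that time is at least $\Lambda/\theta^2$. Therefore
\[
-\varphi'(\theta)=\theta E_\delta[\capa(S);F_\theta]\ge\Lambda\varphi(\theta)/\theta,
\]
and $\varphi(\theta)\le\theta^{-\Lambda}$.

On $F_\theta$ we have $L_x=1$, so the conditional mean of $\psi(x)$ is $1/\theta$. Thus
\[
E_x\bigl[e^{-(\theta^2-1)\capa(S)/2}\bigr]=E_\delta[\psi(x);F_\theta]=\varphi(\theta)/\theta.
\]
Differentiating at $\theta=1$ gives the mean. We also get $E_x[e^{-s\capa(S)}]\le(1+2s)^{-\mu/2}\le e^{-\mu(s-s^2)}$. Markov's inequality with $s=\varepsilon/2$ gives the tail bound.
\end{proof}

\section{Bound by the range}

\subsection{Two martingales}
Let $V\subset\Z^d$ be a box, joined by some edges to an extra vertex $\delta$. Fix the weights, and stop the walk at $\sigma_\delta$. Let $f:V\to\R$ change by at most $1$ along each edge, and put $g_z(y):=f(y)-f(z)$. Let $D\subset V$ contain both ends of each edge along which $f$ changes.

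Below, $\sum_{u\to v}$ runs over the jumps made so far inside $V$, with the local times evaluated at the moment of the jump. Define
\[
O:=\sum_{u\to v}\frac{g_u(v)}{L_u^2},\qquad I:=\sum_{u\to v}\frac{g_v(u)}{L_v^2},
\]
and
\begin{align*}
\sM&:=O-I+\sum_{z,y\in V}W_{zy}\,g_z(y)\Bigl(\frac{L_y}{L_z}-1\Bigr),\\
\sN&:=O-\sum_{z,y\in V}W_{zy}\,g_z(y)\frac{\psi(y)}{\psi(z)}\log L_z.
\end{align*}
In the filtration of the walk alone, the jumps from $z$ to $y$ have compensator $W_{zy}L_y\,dL_z$. Since $d(L_y/L_z)=dL_y/L_z-L_y\,dL_z/L_z^2$, the process $\sM$ is a local martingale in this filtration. Quenched, the same jumps have compensator $W_{zy}(\psi(y)/\psi(z))L_z\,dL_z$. So $\sN$ is a quenched local martingale.

From now on, $\sM$ and $\sN$ are evaluated at $\sigma_\delta$. Their size is controlled by the weighted range
\[
\Sigma:=\sum_{z\in D\text{ visited}}\Bigl(2+\sum_{y\in V}W_{zy}\Bigr).
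\]

\begin{lemma}\label{lem:mart}
For every $x\in V$, $b>0$ and $|\theta|\le1/15$,
\[
E^W_x[e^{\theta\sM};\Sigma\le b]\le e^{8\theta^2b},\qquad E^W_x[\sM^2]\le2E^W_x[\Sigma].
\]
The same bounds hold for $\sN$.
\end{lemma}

\begin{proof}
Put
\[
Q^+:=\sum_{u\to v}1_D(u)L_u^{-4},\qquad Q^-:=\sum_{u\to v}1_D(v)L_v^{-4},\qquad Q:=Q^++Q^-.
\]
The sums of squared jumps $[\sM]$ and $[\sN]$ are at most $2Q$. Write $\Sigma=2n+w$, where $n$ is the number of visited sites of $D$.

Every entrance to a site, other than a first visit, follows an exit from that site with the same local time. So $Q^-\le Q^++n$. Let tildes denote compensators in the filtration of the walk. Differentiating $L_y/L_z^3$ shows that
\[
\tilde Q^--3\tilde Q^+=\sum_{z\in D,\,y\in V}W_{zy}\Bigl(\frac{L_y}{L_z^3}-1\Bigr)\ge-w,
\]
because the terms with $z$ unvisited are nonnegative. Hence $T:=5Q^+-3Q^-$ satisfies, at all times,
\begin{equation}\label{eq:T}
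T\ge Q-4n,\qquad\tilde T\le2w-\tilde Q.
\end{equation}
Take expectations at the $k$-th jump and let $k\to\infty$. This gives $E^W_x[Q]\le E^W_x[\Sigma]$, and the second moment bounds follow.

Let $0\le s\le1/25$. The jumps of $T$ satisfy $|\Delta T|\le5$ and $(\Delta T)^2\le25\Delta Q$. So $e^{s\Delta T}-1\le s\Delta T+s\Delta Q$, and $\exp(sT-s\tilde T-s\tilde Q)$ is a supermartingale. By \eqref{eq:T},
\begin{equation}\label{eq:Qexp}
E^W_x[e^{sQ};\Sigma\le b]\le e^{2sb}.
\end{equation}
The jumps of $2\theta\sM$ are at most $1/2$ in absolute value, and $\log(1+u)\ge u-u^2$ for $|u|\le1/2$. Thus $\exp(2\theta\sM-4\theta^2[\sM])$ is at most the stochastic exponential of $2\theta\sM$, and has mean at most $1$. By the Cauchy--Schwarz inequality and \eqref{eq:Qexp},
\[
E^W_x[e^{\theta\sM};\Sigma\le b]\le E^W_x[e^{8\theta^2Q};\Sigma\le b]^{1/2}\le e^{8\theta^2b}.
\]
For $\sN$, use the stochastic exponential under the quenched law and then average.
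\end{proof}

\subsection{The displacement as a difference of martingales}
For $x,y\in V$, define a measure on pairs consisting of $\beta$ and a trajectory in $V$ from $x$ to $y$ by
\[
m_{xy}(d\beta,d\omega):=2^{-k-1}\prod_{i=1}^kW_{e_i}\cdot e^{-\langle\beta,\ell\rangle/2}\,\nu^W(d\beta)\,ds_0\cdots ds_k.
\]
The ratios of $\psi$ in the quenched law telescope. Hence $\eta_ym_{xy}$ is the law under $P^W_x$ of $\beta$ and the trajectory before $\sigma_\delta$, restricted to the event that $\delta$ is entered from $y$. Reversal maps $m_{xy}$ to $m_{yx}$.

\begin{lemma}\label{lem:identity}
Let $\sZ:=\sN-\sM$. Let $\cG$ be an event determined by the set of visited sites and the number of jumps, on which the number of jumps is bounded. Then
\[
\int_{\cG}\bigl(\sZ(\beta,\omega^*)-\sZ(\beta,\omega)\bigr)\,dm_{xy}=2\bigl(f(y)-f(x)\bigr)\,m_{xy}(\cG).
\]
\end{lemma}

\begin{proof}
The difference $\sZ-I$ depends only on $\beta$ and the final local times. So the integrand is $I(\omega^*)-I(\omega)$, which is bounded on $\cG$.

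Fix a site $z$. If it is visited, let $i$ and $j$ be the indices of its first and last visits. Let $\Phi_z$ reverse the block $(x_i,s_i),\dots,(x_j,s_j)$ and leave the rest of $\omega$ unchanged. This involution preserves $m_{xy}$ and $\cG$. Put
\[
b_z(\omega):=g_z(x_{j+1})-g_z(x_{i-1}),
\]
where a term is omitted if its index is out of range, and $b_z=0$ if $z$ is unvisited.

Let $I_z$ be the part of $I$ that comes from entrances to $z$. The entrance at index $i$ has $L_z=1$. Hence $I_z(\omega)=g_z(x_{i-1})+I^\circ_z(\omega)$, where $I_z^\circ$ depends only on the block. Similarly $I_z(\omega^*)=g_z(x_{j+1})+I^\circ_z(\Phi_z\omega)$. Therefore $I_z(\omega^*)-I_z(\omega)$ and $b_z$ have the same integral over $\cG$.

Next consider
\[
F_z(\omega):=\sum_{l:\,x_l=z}\bigl(g_z(x_{l+1})-g_z(x_{l-1})\bigr).
\]
The function $F_z-b_z$ changes sign under $\Phi_z$, so $F_z$ and $b_z$ also have the same integral. Finally, each jump $u\to v$ contributes $f(v)-f(u)$ to both $F_u$ and $F_v$. So $\sum_zF_z=2(f(y)-f(x))$.
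\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
(i) We may assume $R-r\ge2$. We may also assume $n\ge R-r$, since otherwise the event is empty. Take $V=B_R$, and contract its complement to $\delta$. Add an edge of weight $\eta_0=1/t$ from $0$ to $\delta$. This kills the walk at rate $1/t$ while it is at the origin, and lowers the probability in question by a factor of at most $e$. Choose
\[
f(z)=\max(|z|,r+1),\qquad D=\{z\in V:|z|\ge r+1\},\qquad\Delta=R-r-1.
\]

We first pass from the number of sites to $\Sigma$. In case (E), reveal the weight of an edge when the walk first visits one of its ends. Consider the edges with both ends in $\{|z|\ge r\}$. Their weights, in order of revelation, are i.i.d. They include every edge at a site of $D$, and on our event at most $2dn$ of them are revealed before $\tau_R$. So there is a constant $B\ge1$ such that our event implies $\Sigma\le b:=Bn$, up to an event of probability at most $e^{-n}\le e^{-\Delta^2/n}$. In case (V) this is immediate.

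Fix $W$ and a site $y$ with $|y|=R$. Let $\cG$ be the event that $\Sigma\le b$ and there are at most $k$ jumps. Normalize $m_{0y}$ on $\cG$ to a probability measure. By Lemma \ref{lem:identity}, one of
\[
\sM(\omega),\quad\sN(\omega),\quad\sM(\omega^*),\quad\sN(\omega^*)
\]
has mean at least $\Delta/2$ in absolute value. Apply Jensen's inequality and Lemma \ref{lem:mart}, under $P_0^W$ for the first two and under $P^W_y$ for the last two. With $\theta=\Delta/(32b)\le1/15$, we get
\[
\min(\eta_0,\eta_y)\,m_{0y}(\cG)\le e^{-\theta\Delta/2+8\theta^2b}=e^{-\Delta^2/(128b)}.
\]
Let $k\to\infty$. The $P_0^W$-probability that $\Sigma\le b$ and $\delta$ is entered from $y$ is then at most $(1+t\eta_y)e^{-\Delta^2/(128b)}$. Sum over $y$ and average over $W$.

(ii) Let $\zeta$ have rate $h$. Take $V=B_N$, contract its complement to $\delta$, and join every site to $\delta$ by an extra edge of weight $h$. Choose $f(z)=z_1$ and $D=V$. Put $m=h\sum_{x,y}m_{xy}$, restricted to trajectories with at most $k$ jumps. This measure is invariant under reversal. Let $\Delta$ be the increment of $f$ along the trajectory. By Lemma \ref{lem:identity},
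\[
\int\Delta^2\,dm=\frac12\int\Delta\,\bigl(\sZ(\omega^*)-\sZ(\omega)\bigr)\,dm=-\int\Delta\,\sZ\,dm.
\]
The Cauchy--Schwarz inequality and Lemma \ref{lem:mart} give
\[
\int\Delta^2\,dm\le\int\sZ^2\,dm\le8\sum_{x\in V}E^W_x[\Sigma].
\]
Let $k\to\infty$ and average over $W$. The weight of an edge is independent of the event that it is revealed, so $E_x[\Sigma]\le(2+4da)E[\#A_\zeta]$. The left side becomes
\[
\sum_{x\in V}E_x\bigl[(f(X_\zeta)-f(x))^2;\ X\text{ stays in }V\text{ until }\zeta\bigr].
\]
Divide by $\#V$, let $N\to\infty$, and sum over the coordinates.

(iii) Apply (i) with $r=0$, $t=2^k$ and $n=c'R^2/(k+\log R)$. For small $c'$, the bounds are summable over $k$ and $R$. By the Borel--Cantelli lemma, almost surely
\[
\Bigl(\max_{s\le t}|X_s|\Bigr)^2\le C\,\#\{X_s:s\le t\}\,\log\Bigl(t\max_{s\le t}|X_s|\Bigr)
\]
for all large $t$. In case (V) the jump rate is at most $2da(1+t)$, so $Y^*_t=O(t^2)$ a.s. In case (E) we have $Y^*_n\le n$, and by Lemma \ref{lem:jumps} the $n$-th jump occurs before time $n^2$ for all large $n$. In both cases (iii) follows.
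\end{proof}

\section{Proof of the theorems on speed}

From now on $d\ge3$ and $K:=5d$. For an integer $r\ge1$ and $h>0$, consider the following condition.
\begin{quote}
$J(r,h)$: for every finite connected $S\subset\Z^d$ with $\diam S\ge2r$, every $x\in S$, and every $z\in\R^d$ with $|z-x|\le2r$,
\[
\Lambda_{B_{Kr}(x)}\bigl(S,B_r(z)\bigr)\ge h.
\]
\end{quote}
Diameters are taken in the supremum norm. The next two propositions are proved in Section \ref{sec:props}.

\begin{proposition}\label{prop:renorm}
There is $h_0=h_0(d)$ such that, if $J(r,h_0)$ holds for some $r$, then the walk is not a.s.\ recurrent.
\end{proposition}

\begin{proposition}\label{prop:base}
For every $h$, if the constant $C$ in \eqref{eq:fast} is large enough in terms of $h$, $d$ and an upper bound for $a$, then \eqref{eq:fast} implies $J(10d^2R,h)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
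Apply Proposition \ref{prop:base} with $h=h_0$, and then Proposition \ref{prop:renorm}. By the $0$--$1$ law, the walk is a.s.\ transient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
Use $a_c$ as the upper bound for $a$. By Theorems \ref{thm:Pou} and \ref{thm:criterion}, the bound $P(\tau_R\le t)\le CtR^{-\gamma}\log R$ holds for all $a<a_c$ with one constant $C$. By \eqref{eq:density} and Fatou's lemma, $P(\tau_R\le t)$ is lower semicontinuous in $a$. So the bound holds at $a_c$ as well.

Take $R=2^k$ and $t=2^{k\gamma}k^{-2.1}$. The Borel--Cantelli lemma gives $\tau_{2^k}>2^{k\gamma}k^{-2.1}$ for all large $k$, almost surely. Hence
\[
\max_{s\le t}|X_s|=O\bigl(t^{1/\gamma}(\log t)^{2.1/\gamma}\bigr)\quad\text{a.s.}
\]
in both cases (V) and (E). Since $\gamma\ge2.2$, this proves (i). With Lemma \ref{lem:jumps}, it also proves (ii).
\end{proof}

\section{Proof of Propositions \ref{prop:renorm} and \ref{prop:base}}\label{sec:props}

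\subsection{Enlarging a set by an excursion}
Both proofs rest on one lemma. Suppose that excursions of some kind leave $S$ much more often than the excursions that reach $D$. Then adding one of them to $S$ hardly changes the mean conductance to $D$.

\begin{lemma}\label{lem:enlarge}
There is an absolute constant $C_0$ with the following property. Let $G$ be finite and connected, let $S,D\subset G$ be nonempty, and let $\mu\ge1$ and $\iota>0$. If
\[
\nn_S\{A:\Lambda_G(S\cup A,D)\ge\mu\}\ge\iota,
\]
then
\[
\Lambda_G(S,D)\ge\mu\bigl(1-C_0(\mu/\iota)^{9/10}-C_0\mu^{-1/3}\bigr).
\]
\end{lemma}

\begin{proof}
Put $\lambda=\Lambda_G(S,D)$. We may assume $\lambda<\mu\le\iota/2$. Contract $S$ to a vertex $s$ and $D$ to a vertex $\delta$. Consider the measure
\[
\nn:=\sum_{e=\{s,y\}}W_e\cdot P_y
\]
on the weights, $\beta$, and the walk stopped on hitting $\{s,\delta\}$. The excursions that end at $\delta$ have mass $\lambda$; call the others \emph{returning}. Let $\mathcal A$ be the set of returning excursions whose range $A$ satisfies $\Lambda_G(S\cup A,D)\ge\mu$. Then $\iota':=\nn(\mathcal A)\ge\iota-\lambda\ge\iota/2$. We estimate $\nn[\capa(s);\mathcal A]$ from both sides.

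\emph{Upper bound.} Under $P_s$, condition on there being no jump before $\ell_s=u$. By Lemmata \ref{lem:mono}, \ref{lem:Bayes} and \ref{lem:cap},
\[
E_s[e^{-u\beta_s/2}\capa(s)]\ge(1+\lambda)E_s[e^{-u\beta_s/2}],
\]
with equality at $u=0$. Differentiating there gives $E_s[\beta_s\capa(s)]\le(1+\lambda)E_s[\beta_s]$. Since $\beta_s\psi(s)=\sum_{e=\{s,y\}}W_e\psi(y)$, this says
\[
\nn[\capa(s)]\le(1+\lambda)\,\nn[1].
\]

Weighting by $W_e$ only raises a Gamma parameter by one, so Lemma \ref{lem:Bayes} applies under $\nn$. Given a returning excursion, the network therefore has the law it would have under $P_s$ with stochastically larger admissible weights. In particular, the conditional mean of $\capa(s)$ is at least $1+\lambda$. Subtracting the contribution of the returning excursions outside $\mathcal A$, we obtain
\begin{equation}\label{eq:upper}
\nn[\capa(s);\mathcal A]\le(1+\lambda)(\iota'+\lambda).
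\end{equation}

\emph{Lower bound.} Let $m$ be the minimum of the quenched hitting probability $h_s$ along the excursion. A walk from $\delta$ that hits $A\cup\{s\}$ goes on to hit $s$ before $\delta$ with probability at least $m$. So on $\mathcal A$,
\[
\capa(s)\ge m\capa(A\cup\{s\}).
\]
By Lemma \ref{lem:cap}, given an excursion in $\mathcal A$, we have $\capa(A\cup\{s\})\ge\mu(1-\mu^{-1/3})$ except with probability at most $\exp(-\mu^{1/3}/4)$.

An excursion that reaches a point where $h_s\le1-u$ ends at $\delta$ with quenched probability at least $u$. Hence $\nn(1-m\ge u)\le\lambda/u$, and
\[
\nn[1-m;\mathcal A]\le\int_0^1\min(\iota',\lambda/u)\,du\le10\,\iota'(\lambda/\iota')^{9/10}.
\]
It follows that
\[
\nn[\capa(s);\mathcal A]\ge\iota'\mu(1-\mu^{-1/3})\bigl(1-e^{-\mu^{1/3}/4}-10(\lambda/\iota')^{9/10}\bigr).
\]
Compare this with \eqref{eq:upper}, and use $\lambda/\iota'\le2\mu/\iota$.
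\end{proof}

Fix a finite connected $G\subset\Z^d$. We say that $S$ \emph{extends at rate $\iota$} to a class $\cC$ of sets if $S$ already contains a member of $\cC$, or
\[
\nn_S\{A:S\cup A\text{ contains a member of }\cC\}\ge\iota.
\]

\begin{lemma}\label{lem:chain}
There is an absolute constant $C_1$ with the following property. Let $\cC_0,\dots,\cC_k$ be classes such that, for $j<k$, each member of $\cC_j$ extends at rate $\iota$ to $\cC_{j+1}$. Suppose that
\begin{equation}\label{eq:window}
C_1k^3\le\mu\le\frac{\iota}{C_1k^{10/9}}.
\end{equation}
If $\Lambda_G(S,D)\ge\mu$ for all $S\in\cC_k$, then $\Lambda_G(S,D)\ge\mu/2$ for all $S\in\cC_0$.
\end{lemma}

\begin{proof}
Use backward induction, with monotonicity in $S$. For large $C_1$, each application of Lemma \ref{lem:enlarge} with a value in $[\mu/2,\mu]$ keeps a proportion at least $1-1/(2k)$ of that value.
\end{proof}

\subsection{Proof of Proposition \ref{prop:renorm}}
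Under $J(r,h)$, a set can be extended along any prescribed line.

\begin{lemma}\label{lem:tube}
Assume $J(r,h)$. Let $y_0,\dots,y_k\in\R^d$ satisfy $|y_{i+1}-y_i|\le r$. Let $G$ be finite and connected, and contain every $B_{(K+1)r}(y_i)$. Let $S$ be finite and connected, with $\diam S\ge2r$ and $S\cap B_r(y_0)\ne\emptyset$. Suppose that \eqref{eq:window} holds with $\iota=h$, and that $\Lambda_G(S',D)\ge\mu$ for every finite connected $S'\supset S$ that meets all the $B_r(y_i)$. Then $\Lambda_G(S,D)\ge\mu/2$.
\end{lemma}

\begin{proof}
Let $\cC_j$ consist of the finite connected supersets of $S$ that meet $B_r(y_i)$ for all $i\le j$. Let $S'\in\cC_j$ and $x\in S'\cap B_r(y_j)$. Then $|y_{j+1}-x|\le2r$ and $B_{Kr}(x)\subset G$, so $\Lambda_G(S',B_r(y_{j+1}))\ge h$. Thus $S'$ extends at rate $h$ to $\cC_{j+1}$. Apply Lemma \ref{lem:chain}.
\end{proof}

In three or more dimensions there is room for many such extensions in parallel.

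\begin{lemma}\label{lem:step}
There are $M$ and $h_0$, depending only on $d$, such that $J(r,h)$ implies $J(Mr,2h)$ whenever $h\ge h_0$.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ depend only on $d$, and $M$ is a large integer. Let $S,x,z$ be as in $J(Mr,2h)$. Translate so that $x=0$, and put $D=B_{Mr}(z)$. The set $S$ contains a path in $B_{Mr}$ from $0$ to a point $v$ with $|v|=Mr$. We construct order $M$ disjoint combs that join this path to $D$.

Let $\xi_0$ be a unit vector orthogonal to $z$ with $\xi_0\cdot v\ge0$. Put $\varepsilon=1/(16\sqrt d)$, and let $\xi$ be the unit vector in the direction of $\xi_0+\varepsilon v/\|v\|$. Then
\[
\xi\cdot v\ge\varepsilon Mr/2,\qquad|\xi\cdot z|\le Mr/8.
\]
Put $\varrho=(K+1)\sqrt d\,r$. For $1\le j\le\lfloor\varepsilon Mr/(8\varrho)\rfloor$, choose $x_j$ on the path with $|\xi\cdot x_j-4j\varrho|\le1$. Let $z_j$ be the orthogonal projection of $z$ on the hyperplane through $x_j$ with normal $\xi$. Then $\|z_j-z\|\le Mr/4$. Since $d\ge3$, there is a unit vector $u_j$ orthogonal to both $\xi$ and $z_j-x_j$. With $q=\lfloor\sqrt M\rfloor$, the $j$-th comb consists of
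\begin{itemize}
\item a \emph{spine}, the segment from $x_j$ to $x_j+3q\varrho u_j$;
\item $q$ \emph{teeth}, the segments from $x_j+3i\varrho u_j$ to $z_j+3i\varrho u_j$, for $1\le i\le q$.
\end{itemize}

Thicken each segment by taking the union of the boxes $B_{(K+1)r}(y)$ over its points $y$. The thickened teeth of one comb are disjoint. The thickened combs $G_j$ lie in disjoint slabs. For large $M$ they are contained in $B_{KMr}$, and the box of radius $r$ around the far end of each tooth lies in $D$.

A tooth can be traversed in $k_1=\lceil CM\rceil$ steps of length at most $r$. Put $\mu_1=h/(C_1k_1^{10/9})$. Let $S'\supset S$ be finite and connected, and meet the box of radius $r$ around the base of every tooth of the $j$-th comb. Apply Lemma \ref{lem:tube} in each thickened tooth. Its last hypothesis is automatic there, since a set that reaches the far end meets $D$. By \eqref{eq:parallel},
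\[
\Lambda_{G_j}(S',D)\ge\mu_2:=q\mu_1/2,\qquad chM^{-11/18}\le\mu_2\le ChM^{-11/18}.
\]

The spine can be traversed in $k_2=\lceil C\sqrt M\rceil$ steps that pass through the bases of all the teeth. Since $k_2^{10/9}\le CM^{10/18}$, the upper bound in \eqref{eq:window} holds for $\mu_2$ and $k_2$ when $M$ is large. Lemma \ref{lem:tube} in $G_j$ gives $\Lambda_{G_j}(S,D)\ge\mu_2/2$. By \eqref{eq:parallel} again,
\[
\Lambda_{B_{KMr}}(S,D)\ge cM\mu_2\ge cM^{7/18}h.
\]
Fix $M$ so that this is at least $2h$. Then choose $h_0$ so that the lower bound in \eqref{eq:window} holds in both applications.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:renorm}]
By Lemma \ref{lem:step}, $J(r_j,2^jh_0)$ holds for all $j\ge0$, where $r_j=M^jr$. Put $k=2M+1$ and $\mu_j=2^jh_0/(C_1k^{10/9})$. We take $h_0$ large enough that $\mu_0\ge C_1k^3$.

Fix $N>r$, let $G$ be a sufficiently large box, and put $D=G\setminus B_N$. We claim that $\Lambda_G(S,D)\ge\mu_j/2$ for every finite connected $S\ni0$ with $\diam S\ge2r_j$. This is trivial if $r_j>N$, since $S$ then meets $D$. Suppose it holds for $j+1$. Let $y_i=(ir_j,0,\dots,0)$ for $0\le i\le k$. A set that contains $0$ and meets $B_{r_j}(y_k)$ has diameter at least $2r_{j+1}$. As $\mu_{j+1}/2=\mu_j$, Lemma \ref{lem:tube} gives the claim for $j$.

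Taking $j=0$ and $S=B_r$, we get
\[
\sum_{x\in S,\,y\notin S}E\bigl[W_{xy}P^W_y(\tau_N<\sigma_S)\bigr]\ge\mu_0/2\qquad\text{for all }N>r.
\]
Let $N\to\infty$. For some $y$, the walk started at $y$ avoids $S$ forever with positive probability. By translation invariance, the walk is not a.s.\ recurrent.
\end{proof}

\subsection{Proof of Proposition \ref{prop:base}}
A translate $y+A$ meets $S$ exactly when $y$ lies in the difference set $S-A$. In view of Lemma \ref{lem:reverse}, we need lower bounds on such sets. The first step below is a quantitative form of the known fact that a sum of $d$ continua in independent directions has nonempty interior (cf.\ \cite{BJJ}).

\begin{lemma}\label{lem:sumset}
Suppose that a finite set $S\subset\Z^d$ contains $d$ nearest-neighbor paths with end-to-end vectors $v_1,\dots,v_d$. Then for every finite nonempty $A\subset\Z^d$,
\[
\#(S-A)\ge c\,(\#A)^{1-1/d}\,|\det(v_1,\dots,v_d)|^{1/d}.
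\]
\end{lemma}

\begin{proof}
Assume that the determinant is nonzero. Parametrize the paths by polygonal curves $\phi_i:[0,1]\to\R^d$, and extend them by $\phi_i(s+1)=\phi_i(s)+v_i$. The map $(s_1,\dots,s_d)\mapsto\sum_i\phi_i(s_i)$ differs from a linear isomorphism by a bounded continuous function. By Brouwer's fixed point theorem, it is onto.

Hence the translates of $\sum_i\phi_i([0,1])$ by the lattice $\sum_i\Z v_i$ cover $\R^d$, and this set has volume at least $|\det(v_1,\dots,v_d)|$. It lies within distance $d$ of the $d$-fold sum $S+\dots+S$, so
\[
\#(S+\dots+S)\ge c\,|\det(v_1,\dots,v_d)|.
\]
Pl\"unnecke's inequality (see \cite{Pet}) states that if $\#(A'+S)\le\alpha\,\#A'$, then the $d$-fold sum of $S$ has at most $\alpha^d\,\#A'$ elements. Apply it with $A'=-A$.
\end{proof}

Let $\Pi$ be the group of signed permutations of the coordinates. For every unit vector $\xi$ and every $v$,
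\begin{equation}\label{eq:sym}
\max_{\pi\in\Pi}\ \xi\cdot\pi v\ge|v|/\sqrt d.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Put $p=P(\tau_R\le t)$. If the constant in \eqref{eq:fast} is large, then $R$ is large, $t\le R^3$ and $p\ge R^{-3}$. Define
\[
\rho=\Bigl\lfloor\frac{R}{100d^2}\Bigr\rfloor,\qquad n=\frac{c_1R^2}{\log R},\qquad w=R^{3-\gamma}=R^{\frac{d+1}{2d-1}}.
\]
Call $S$ a \emph{seed at $x$} if it is connected, $x\in S\subset B_\rho(x)$, it has a point at distance $\rho$ from $x$, and $\#S\ge n$.

Apply Theorem \ref{thm:range} (i) twice, with $c_1$ small. With probability at least $p/2$, we have $\tau_R\le t$, the set $A_{\tau_\rho}$ is a seed at $0$, and $A_{\tau_R}$ has at least $n$ points of norm at least $R/2$. Cover this annulus by a bounded number of boxes of radius $\rho$. We find a deterministic $u$ with $R/2\le|u|\le R$ such that, writing $A':=A_{\tau_R}\cap B_\rho(u)$, the event
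\[
\cG:=\{\tau_R\le t,\ A_{\tau_\rho}\text{ is a seed at }0,\ \#A'\ge cn\}
\]
has probability at least $cp$.

We use two kinds of extension. Both are valid in any $G$ that contains $B_{3R}(x)$.

\emph{Jump.} Let $S\subset B_{3d\rho}(x)$ and $\pi\in\Pi$. Then $S$ extends, at rate
\begin{equation}\label{eq:jump}
t^{-1}E\bigl[\#(S-\pi A');\cG\bigr],
\end{equation}
to a seed at a point of $B_{(3d+1)\rho}(x-\pi u)$.

Indeed, suppose $\cG$ holds and $y\in S-\pi A'$. Then $y$ lies in this box, and so is at distance more than $\rho$ from $S$. The walk $y+\pi X$ hits $S$ by time $t$, before it leaves $B_R(y)$ and after it has traced a seed at $y$. For each fixed $y$ this walk has law $P_y$. Lemma \ref{lem:reverse} gives \eqref{eq:jump}.

\emph{Widening.} Let $S\subset B_{k\rho}(x)$ be connected and contain a seed at $x$, where $k\le3d$. Let $\xi$ be a unit vector. Then $S$ extends, at rate
\begin{equation}\label{eq:widen}
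c\,\frac pt\cdot\frac{nR}{w},
\end{equation}
to a connected superset of $S$ in $B_{(k+2)\rho}(x)$ that has a point $y$ with $|\xi\cdot(y-x)|\ge w$.

To see this, assume that $S$ has no such point. By \eqref{eq:sym} there is $\pi$ such that, with probability at least $cp$, we have $\tau_\rho\le t$ and $\xi\cdot\pi X$ reaches $\rho/\sqrt d$ before $\tau_\rho$. On this event, choose $a_j\in\pi A_{\tau_\rho}$ with $|\xi\cdot a_j-4jw|\le1$, for $1\le j\le cR/w$. The sets $S-a_j$ are disjoint and have at least $n$ points each. Each of their points $y$ satisfies $|\xi\cdot(y-x)|\ge w$, and $y+\pi X$ hits $S$ by time $t$ without leaving $B_\rho(y)$. Lemma \ref{lem:reverse} gives \eqref{eq:widen}.

\emph{From a seed to a seed.} Start from a seed at $x$. It contains a point $x+v_1$ with $|v_1|=\rho$. Widen it $d-1$ times, each time in a direction orthogonal to the vectors already found. The result is a connected subset of $B_{3d\rho}(x)$ containing $x,x+v_1,\dots,x+v_d$, with $|\det(v_1,\dots,v_d)|\ge\rho w^{d-1}$. By Lemma \ref{lem:sumset}, for \emph{every} $\pi$ its jump rate \eqref{eq:jump} is at least
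\begin{equation}\label{eq:jumprate}
c\,\frac pt\,n^{1-1/d}\,(Rw^{d-1})^{1/d}.
\end{equation}
The exponent \eqref{eq:gamma} is chosen so that the powers of $R$ in \eqref{eq:widen} and \eqref{eq:jumprate} agree. Both rates are at least
\[
\iota:=c\,\frac pt\cdot\frac{R^\gamma}{\log R}.
\]

\emph{From a path to a seed.} Let $S_0\subset B_\rho(x)$ be a path from $x$ to a point at distance $\rho$. By \eqref{eq:sym}, applied successively, the set $\bigcup_\pi\pi(S_0-x)$ contains $d$ paths whose end-to-end vectors have determinant at least $(\rho/\sqrt d)^d$ in absolute value. By Lemma \ref{lem:sumset},
\[
\sum_{\pi\in\Pi}\#(S_0-\pi A')\ge c\,n^{1-1/d}R\quad\text{on }\cG.
\]
So for \emph{some} $\pi$, the rate \eqref{eq:jump} is at least \eqref{eq:jumprate}. Thus $S_0$ extends at rate $\iota$ to a seed at a point of $B_{2R}(x)$.

\emph{Steering.} Put $r=10d^2R$, and let $S,x,z$ be as in $J(r,h)$. Take $G=B_{Kr}(x)$ and $D=B_r(z)$. The set $S$ contains a path $S_0$ as above, which extends to a seed at some $y$ with $\|y-z\|\le3\sqrt d\,r$.

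Suppose we have a seed at $y$ with $\|y-z\|>r$. Let $\xi$ be the unit vector from $y$ towards $z$. By \eqref{eq:sym}, choose $\pi$ with $-\xi\cdot\pi u\ge R/(2\sqrt d)$. After $d-1$ widenings and one jump, we obtain a seed at a point $y'$ with
\[
\xi\cdot(y'-y)\ge\frac{R}{4\sqrt d},\qquad\|y'-y\|\le2\sqrt d\,R.
\]
Therefore
\[
\|y'-z\|^2\le\|y-z\|^2-\frac{rR}{2\sqrt d}+4dR^2\le\|y-z\|^2-R^2.
\]
After at most $k=k(d)$ extensions, each at rate $\iota$, we reach a set that meets $D$. All the seeds are centered within $(3\sqrt d+2)r$ of $x$, so every extension is valid in $G$.

Apply Lemma \ref{lem:chain} with $\mu=\max(2h,C_1k^3)$, taking for $\cC_j$ the sets that can arise after $j$ extensions; a set that meets $D$ is left unchanged. If the constant in \eqref{eq:fast} is large enough, then $\iota\ge C_1k^{10/9}\mu$. We conclude that
\[
\Lambda_G(S,D)\ge\Lambda_G(S_0,D)\ge h.\qedhere
\]
\end{proof}

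\appendix

\section{Monotonicity of the mean conductance}\label{app}

We derive Lemma \ref{lem:mono} from two published results. Both concern deterministic weights on a finite connected graph with vertex set $V\cup\{\delta\}$, and a vertex $s\in V$.
\begin{itemize}
\item[(a)] (\cite{Pou}, Theorem 6 of the arXiv version.) For convex $F$, the integral $\int F(\psi(s))\,d\nu^W$ is nonincreasing in $W$.
\item[(b)] (\cite{SZ}, Lemma 5; restated in \cite{Pou}.) Let $H^\circ$ be the restriction of $H$ to $V\setminus\{s\}$, and put
\[
w:=W_{s\delta}+\sum_{y,z\in V\setminus\{s\}}W_{sy}\,(H^\circ)^{-1}(y,z)\,\eta_z.
\]
Under $\nu^W$, the law of $H^\circ$ does not depend on $W_{s\delta}$. Given $H^\circ$, the variable $\psi(s)$ is inverse Gaussian with mean $1$ and variance $1/w$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
It suffices to treat deterministic weights and disjoint $S,U$. Apart from the weight of the edges that join $S$ directly to $U$, the quantity $\Lambda_G(S,U)$ equals
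\begin{equation}\label{eq:pathsum}
\sum_{x\in S,\,x'\in U}\ \sum_{y,y'\notin S\cup U}W_{xy}W_{y'x'}\int_0^\infty P^W_y(X_t=y',\ t<\sigma_{S\cup U})\,dt.
\end{equation}
By \eqref{eq:density}, this is symmetric in $S$ and $U$. Monotonicity in $U$ is clear from the definition, and monotonicity in $S$ follows by symmetry.

For monotonicity in the weights, we may take $G$ connected. Contract $S$ to $s$ and $U$ to $\delta$. Since $\capa(s)=w\psi(s)$, (b) and \eqref{eq:meancap} give $\Lambda_G(S,U)=\int w\,d\nu^W$. Now add an edge of weight $N$ between $s$ and $\delta$. By (b), the second moment of $\psi(s)$ becomes
\[
1+\int\frac{1}{N+w}\,d\nu^W,
\]
and by (a) this is nonincreasing in $W$. Hence $\int Nw/(N+w)\,d\nu^W$ is nondecreasing in $W$. Let $N\to\infty$.

By \eqref{eq:density} and Fatou's lemma, \eqref{eq:pathsum} is lower semicontinuous in $W$, including at weights that vanish. So deleting edges does not increase $\Lambda_G$. Deleting all edges outside $G_1,\dots,G_m$ gives \eqref{eq:parallel}.
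\end{proof}

\end{document}
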